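# Robust embeddings for arbitrary decompositions of the 4-ball, and the Whitehead double of the Borromean rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Krushkal found a decomposition $D^4=A\cup B$ with a side that is robustly embedded but not robust. He asked whether every decomposition has a robustly embedded side. We prove, for every decomposition, that if an essential link bounds acyclically linked standard copies of one side, then the other side is robustly embedded. The same method proves Freedman's conjecture that the Whitehead double of the Borromean rings is not freely slice.

## 1. Introduction

Manifolds are topological, embeddings are locally flat, and cohomology is rational. A link is *essential* if it is not link homotopic to the unlink.

A *decomposition* $D^4=A\cup B$ splits the ball along a connected 3-manifold $Y$ bounded by the Heegaard torus of $S^3$. For a side $M$, let $M^c$ be the other side, $\partial^+M=M\cap S^3$, and $V_M=H^1(M,\partial^+M)$.

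An embedding $(M,\partial^+M)\to(D^4,S^3)$ is *untwisted* if it preserves the zero framing of the core of $\partial^+M$. It is *standard* if it extends to a homeomorphism of $D^4$. A link *bounds* disjoint copies of sides if it is formed by their cores. The side $M$ is *robust* if no essential link bounds copies of $M$. It is *robustly embedded* if no essential link bounds standard copies.

### Previous results

- Krushkal [K1] constructed a decomposition in which neither side is robust. In [K2] he proved that one side of it is robustly embedded, and asked whether every decomposition has such a side.
- Obstructions are known for other special families of decompositions [FL, K3]. Freedman and Krushkal [FK] showed that the link-homotopy version of the A-B slice problem has a solution.
- Three 2026 preprints of OpenAI disprove the disc embedding conjecture [O1, O2] and construct a Poincaré pair with free fundamental group that has no manifold model relative to its boundary [O3, §2]. Their obstruction uses a specially built boundary, with at least five cuts and commutator relations for every triple of them. It is not an obstruction for the Borromean rings.

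### New results

If $M$ and $M'$ are disjoint and standardly embedded, then $M'$ lies in a copy of $M^c$. Restriction gives a *linking map* $V_{M^c}\to V_{M'}$. Since $V_{M^c}\cong H_2(M)$, this map records the linking numbers of 2-cycles in $M$ with 1-cycles in $M'$. Draw an arrow $M\to M'$ when it is nonzero. A family is *acyclic* if these arrows form no oriented cycle.

**Theorem A.** *Let $D^4=A\cup B$ be any decomposition. Suppose an essential link bounds an acyclic family of standard copies of one side. Then no essential link bounds untwisted copies of the other side. In particular, the other side is robustly embedded.*

**Corollary.** *Every decomposition has a side such that no essential link bounds an acyclic family of standard copies of it. If essential links bound untwisted copies of each side, as in [K1], then both sides have this property.*

An *A-B slicing* of an $n$-component link $L$ consists of $n$ decompositions and disjoint standard embeddings of their $2n$ sides. The two sides of the $i$th decomposition are attached to $L_i$ and to its untwisted parallel. Call the slicing *nilpotent* if all sufficiently long composites of its linking maps vanish.

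**Theorem B.** *No essential link has a nilpotent A-B slicing.*

The application in [K2] was that one decomposition cannot solve the canonical surgery problems. These problems have no solution at all.

**Theorem C.** *Let $L$ be essential with vanishing linking numbers, and let $\mathrm{Wh}(L)$ be an untwisted Whitehead double, with any clasp signs. Zero surgery on $\mathrm{Wh}(L)$ bounds no compact 4-manifold homotopy equivalent to a wedge of circles. Hence $\mathrm{Wh}(L)$ is not freely slice.*

The last sentence follows because the exterior of free slice discs is such a manifold [K1, §2]. For the Borromean rings, Theorem C is Freedman's conjecture [F], in the form stated in [K1, §2]. It is nearly sharp: Whitehead doubles of homotopically trivial$^+$ links are freely slice [FT].

**What is not proved.** Krushkal's question remains open when both sides use cyclically linked families. His theorem allows cyclic linking for his particular example, so Theorem A does not formally contain it. We do not exclude non-nilpotent A-B slicings, or slice discs that are not free.

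### Method

We use the framework of [O1, O2]: Chern–Simons potentials of cuts, their algebraisation, independent conjugations, and truncated de Rham complexes in characteristic $p$. Lemma 3.2, Proposition 3.5 and Proposition 4.2 have close counterparts there. We prove the versions we need and assume no result of those preprints.

The main new steps are a stabilisation that isolates the first non-repeating Milnor invariants (§4.1), and a pair of dual lattices attached to the two sides (§5). An essential link forces a pole into one lattice, and duality forbids such a pole in both.

## 2. Walls and fillings

Let $\mathcal A(Z)$ be Sullivan's algebra of rational piecewise polynomial forms on a simplicial complex $Z$ [S]. It computes $H^*(Z)$, and restriction to a subcomplex is onto. Tori are triangulated linearly, so a basis $(a,b)$ has dual linear forms $da,db$.

A *wall* consists of:

- a compact connected oriented 3-manifold $Y$ with torus boundary $T$;
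- a positive basis $(a,b)$ of $H_1(T;\mathbb Z)$, with $b$ rationally null in $Y$;
- a splitting $V:=\ker(H^1Y\to H^1T)=V_A\oplus V_B$.

Its *sides* are the symbols $A$ and $B$. Side $A$ has meridian $a$ and longitude $b$. Side $B$ has meridian $b$ and longitude $a$.

Let $L$ be either the unknot or a *minimal* essential link, meaning that no proper sublink is essential. Let it have $n$ components and exterior $E$. Mark the boundary tori by bases $(m_i+k_i\ell_i,\ \ell_i)$, where $m_i,\ell_i$ are the usual meridian and longitude, and $k_i=0$ if $n\le2$.

Given sides $M_i$ of walls $Y_i$, form the closed manifold $Z=E\cup\bigcup Y_i$. Here the meridian and longitude of $M_i$ are matched, up to signs, with the marked basis. If $n=2$, we require both sides to have type $B$.

A *filling* is a map $\mathcal X\to\mathcal A(Z)$ of commutative differential graded algebras with these properties.

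- **(F1)** $H^3(\mathcal X)\to H^3(Z)$ is zero.
- **(F2)** $H^2(\mathcal X)\to\bigoplus H^2(Y_i)$ is injective.
- **(F3)** Evaluation of $H^1(\mathcal X)$ on the meridians of the type $A$ sides is onto. Its kernel $K$ restricts isomorphically onto the graph of a linear map $\mathsf T:\bigoplus V_{M_i^c}\to\bigoplus V_{M_i}$.

**Lemma 2.1.** *A decomposition determines a wall. Untwisted copies of sides bounded by $L$, both of type $B$ if $n=2$, determine a filling. If the copies are standard, the diagonal blocks of $\mathsf T$ vanish and the other blocks are the linking maps. In particular, each side has a one-component filling with $\mathsf T=0$.*

*Proof.* The meridian of $M$ is the curve that bounds in $\partial^+M$. Let $X$ be the exterior of the copies. Mayer–Vietoris gives
$$H^1(Y)=H^1(A)\oplus H^1(B),\qquad \bigoplus H^q(Y_i)=H^q(X)\oplus\bigoplus H^q(M_i)\quad(q=1,2).\tag{2.1}$$
The image of $H^1(Y)$ in $H^1(T)$ is a line, and classes from a side vanish on its meridian. So exactly one side has zero image in $H^1(T)$. Naming that side $A$ gives a wall.

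Take for $\mathcal X$ the forms on a simplicial model of $X$ containing $Z=\partial X$. Then (F1) and (F2) are immediate.

By (2.1), $H^1(X)\cong\bigoplus H^1(Y_i)/H^1(M_i)$. A type $B$ summand is $V/V_B$. On a type $A$ summand, evaluation on the meridian is onto, with kernel $V/V_A$. Classes in $K$ vanish on all the meridians, hence on $H_1(E)$, so they restrict into $\bigoplus V_i$. This proves (F3).

For standard copies, a class $\xi\in V_{M_j^c}$ restricts to an element of $K$. That element equals $\xi$ on $Y_j$ and $\xi|_{M_i}$ on $Y_i$ for $i\ne j$. ∎

## 3. Potentials

Fix $N\ge2$ at least as large as the number of components of each link considered. Put $\mathfrak g=\mathfrak{gl}_N(\mathbb Q)$ and $\langle x,y\rangle=\operatorname{tr}(xy)$. Let $S$ be a formal power series ring over $\mathbb Q$. The maximal ideal of the ring in use is always denoted $\mathfrak n$. Put $\Gamma(S)=1+\mathfrak g\otimes\mathfrak n$. A matrix lies in an ideal if its entries do.

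We use the following form of Tougeron's implicit function theorem.

**Lemma 3.1.** *Let $\Psi\in S[[w]]$ and $w^0\in\mathfrak n$. Suppose the first derivatives of $\Psi$ at $w^0$ generate $\mathfrak j\subset\mathfrak n$, and that $\Psi(w^0)\in\mathfrak b\mathfrak j^2$ for an ideal $\mathfrak b$. Assume that $\mathfrak b\subset\mathfrak n$, or that the Hessian at $w^0$ lies in $\mathfrak n$. Then $\Psi(w^0+\delta)=0$ for some $\delta\in\mathfrak b\mathfrak j$.*

*Proof.* Let $r$ be the gradient, and write $\Psi(w^0)=r^tQr$ with $Q\in\mathfrak b$. For a matrix $C$,
$$\Psi(w^0+Cr)=r^t\bigl(Q+C+C^tR(Cr)C\bigr)r,$$
where $R$ is the second-order Taylor remainder. Either hypothesis makes $C\mapsto-Q-C^tR(Cr)C$ an $\mathfrak n$-adic contraction on matrices in $\mathfrak b$. ∎

### 3.1. The Chern–Simons functional

A *connection* is a formal series $\theta$ of $\mathfrak g$-valued 1-forms with no constant term. Its curvature is $\Theta=d\theta+\theta^2$.

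We use standard deformation theory [GM, §6]. Connections flat modulo $\mathfrak j$, up to based gauge equivalence modulo $\mathfrak j$, correspond to homomorphisms $\pi_1\to\Gamma(S/\mathfrak j)$. The curvature of such a connection is closed modulo $\mathfrak n\mathfrak j$. For $\mathfrak n\mathfrak j\subset\mathfrak j'\subset\mathfrak j$, its class in $H^2\otimes\mathfrak g\otimes\mathfrak j/\mathfrak j'$ vanishes exactly when the holonomy lifts to $S/\mathfrak j'$.

Consider a compact connected oriented 3-manifold whose boundary is a possibly empty union of tori. Give each torus a positive basis $(a_i,b_i)$ and an arc to the base point. Let $\rho$ be a representation in $\Gamma(S/\mathfrak j)$, and let $x_i,y_i$ lift $\log\rho(a_i),\log\rho(b_i)$ to $S$.

Choose $\theta$ equal to $x_i\,da_i+y_i\,db_i$ on the boundary, such that modulo $\mathfrak j$ it is flat, has holonomy $\rho$, and has trivial transport along the arcs. Put
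$$\mathrm{CS}(\theta)=\int\operatorname{tr}\left(\tfrac12\theta\,d\theta+\tfrac13\theta^3\right),\qquad \Phi=\mathrm{CS}(\theta)+\tfrac12\sum\langle x_i,y_i\rangle.$$
Stokes' theorem gives the first variation
$$\delta\Phi=\int\operatorname{tr}(\delta\theta\,\Theta)+\sum\langle y_i,\delta x_i\rangle.\tag{3.1}$$
By (3.1) and the Bianchi identity, gauge transformations trivial on the boundary preserve $\Phi$. Any two choices of $\theta$ agree modulo $\mathfrak j$ after such a transformation. By (3.1) again, **$\Phi$ modulo $\mathfrak j^2$ depends only on $\rho$ and the $x_i$.**

### 3.2. The potential of a wall

Choose loops $a,c_1,\dots,c_m$ forming a basis of $H_1(Y)$, and include them in a finite presentation of $\pi_1Y$. Send them to $1+\Lambda,1+v_1,\dots,1+v_m$. We regard $v$ as a point of $\mathbf V=V\otimes\mathfrak g$.

Let $\mathcal O$ be the ring of algebraic power series in $(\Lambda,v)$, and $\hat{\mathcal O}$ its completion. We use the same letter for an ideal of $\mathcal O$ and its extension.

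By the implicit function theorem, suitable relators determine the images of the other generators in $\Gamma(\mathcal O)$. The remaining relators generate an ideal $J\subset\mathfrak n^2$. The resulting representation over $\mathcal O/J$ is universal for representations in the groups $\Gamma(S/\mathfrak j)$.

Lift the image of $b$ to $U\in\Gamma(\mathcal O)$. Put $\lambda=\log(1+\Lambda)$ and $u=\log U$, so that $u\in\mathfrak n^2$. Choose a connection as in §3.1 with $(x,y)=(\lambda,u)$, and let $h(\Lambda,v)$ be its value of $\Phi$.

**Lemma 3.2.** *The derivatives $\partial_vh$ generate $J$, and $\partial_\lambda h\equiv u\pmod J$. Thus $h\in\mathfrak n^3$, and its full gradient ideal is $I=J+(U-1)$.*

*Proof.* Formula (3.1) gives the congruence and shows that $J':=(\partial_vh)+\mathfrak nJ$ lies in $J$. The forms $\partial_v\theta(0)$ represent a basis of $H^1(Y,T)\otimes\mathfrak g$. By (3.1) and Poincaré duality, the curvature class vanishes modulo $J'$.

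The representation therefore lifts modulo $J'$. Universality gives a substitution, congruent to the identity modulo $J$, that sends $J$ into $J'$. Since $J\subset\mathfrak n^2$, this substitution acts trivially on $J/\mathfrak nJ$. Hence $J'=J$, and Nakayama's lemma applies. ∎

### 3.3. The potential of a link

In a power series ring whose variables include matrices $x_1,\dots,x_n$, let $\mathfrak m_i$ be generated by the entries of $x_i$. Put
$$\mathfrak m=\sum\mathfrak m_i,\qquad \mathfrak s=\sum\mathfrak m_i^2,\qquad\mathfrak r=\mathfrak m\mathfrak s,\qquad \mathfrak d_i=\mathfrak m\mathfrak m_i+\mathfrak s+\mathfrak m^{n-1}.$$
For $n\ge2$, the pigeonhole principle gives $\mathfrak m^{n+1}\subset\mathfrak r$. For $n=2$ we have $\mathfrak r=\mathfrak m^3$.

**Lemma 3.3.** *Let $n\ge3$, and let $f_0(x_1,\dots,x_n)$ be multilinear. Then $\mathfrak d_i^2\subset\mathfrak r$, and $\partial_{x_i}(f_0+\mathfrak r)\subset\mathfrak d_i$. A substitution $x_i\mapsto x_i+\delta_i$ with $\delta_i\in\mathfrak d_i$ is an automorphism preserving $\mathfrak r$ and $f_0+\mathfrak r$.*

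*Proof.* The first two claims follow by expanding, since $\mathfrak d_i\subset\mathfrak m^2$. We have $(\mathfrak m_i+\mathfrak d_i)^2\subset\mathfrak s+\mathfrak m^n$, so the substitution maps $\mathfrak r$ into itself. It maps $\mathfrak r$ onto itself because the ring is Noetherian. It changes $f_0$ by an element of $\mathfrak m^{n+1}$. ∎

By Milnor's presentation of the nilpotent quotients of a link group [M2], the universal representation of $\pi_1E$ sends $m_i$ to $e^{x_i}$. It is defined modulo the ideal $J_L$ generated by the commutators $[x_i,\ell_i(x)]$, where $\ell_i(x)$ is the logarithm of the longitude word.

A link is essential exactly when some non-repeating $\bar\mu$-invariant is nonzero [M1, M2]. For a minimal essential link, therefore,
$$\ell_i\equiv\ell_i^0:=\sum\bar\mu(j_1\cdots j_{n-1}i)\,x_{j_1}\cdots x_{j_{n-1}}\pmod{\mathfrak m\mathfrak m_i+\mathfrak s}.$$
The sum runs over orderings of the other indices, and some coefficient is nonzero.

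Let $f$ be $\Phi$ of the universal representation, written in the logarithms of the marked meridians. For the unknot we have $f=0$, and we put $f_L=0$.

**Lemma 3.4.** *For $n\ge2$ we have $f\in f_L+\mathfrak r$, where $f_L$ is multilinear and is not identically zero on traceless matrices.*

*Proof.* First let all $k_i$ be zero. We have $\mathfrak mJ_L\subset\mathfrak r$. So (3.1) gives
$$\langle x_i,\partial_{x_i}f\rangle\equiv\langle x_i,\ell_i^0\rangle\pmod{\mathfrak r}.$$
Comparing monomials shows that $f\equiv f_L:=\langle x_i,\ell_i^0\rangle$, for every $i$. The matrix units $E_{12},E_{23},\dots,E_{n1}$, in a suitable order, detect any nonzero coefficient.

For general $k_i$, we replace $x_i$ by $x_i+k_i\ell_i$ and add $\frac12\sum k_i\langle\ell_i,\ell_i\rangle$ to $f$. Lemma 3.3 applies. ∎

### 3.4. The identity given by a filling

A *potential* is a series $G(x;w)$ with a *parameter* $x\in\mathfrak g$ and *fibre variables* $w$. Attach to the sides of a wall the potentials
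$$h_A(x;v)=h(x,v),\qquad h_B(x;\Lambda,v)=\langle x,\Lambda\rangle-h(\Lambda,v).$$

Given potentials $G_i$, signs $\varepsilon_i$ and a series $f$, a *solution* is a family of series $\phi_i(x_1,\dots,x_n,t)$ without constant terms such that
$$f+\sum\varepsilon_iG_i(x_i;\phi_i)=0.\tag{3.2}$$
Its *tangent* is the linear map $\partial_t\phi(0)$.

For $g\in GL_N(\mathbb Q)^n$, put $f_L^g(x)=f_L(\mathrm{Ad}_{g_1}x_1,\dots,\mathrm{Ad}_{g_n}x_n)$. Let $K^g\subset\bigoplus\mathbf V_i$ be the graph of the map with blocks $\mathsf T_{ij}\otimes\mathrm{Ad}(g_i^{-1}g_j)$.

**Proposition 3.5.** *A filling determines signs $\varepsilon_i$ with the following property. For each $g$, the potentials $h_{M_i}$ have a solution for some $f\in f_L^g+\mathfrak r$, with $f=0$ if $n=1$. Its tangent is an isomorphism onto $K^g$, with zero $\Lambda$-components.*

*Proof.* **A family on $\mathcal X$.** Let $S_0$ be the ring of formal functions on $H^1(\mathcal X)\otimes\mathfrak g$. Let $\theta_1$ be a tautological closed 1-form, linear in the coordinates. Choose a linear map $q:\mathcal X^2\to\mathcal X^1$ such that $dq$ projects onto the exact forms. Solve $\theta=\theta_1-q(\theta^2)$ recursively.

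Then $\Theta=(1-dq)\theta^2$. Let $\mathfrak j_0\subset\mathfrak n^2$ be the ideal generated by its coefficients. Modulo $\mathfrak n\mathfrak j_0$, the form $\Theta$ is closed and lies in a complement of the exact forms. So the coefficients of its cohomology class span $\mathfrak j_0/\mathfrak n\mathfrak j_0$.

The holonomy on $Y_i$ is induced by a point $w_i=(\Lambda_i,v_i)$ over $S_0$. By Lemma 3.2, the derivatives $\partial_vh_i(w_i)$ lie in $\mathfrak j_0$. The holonomy on each $Y_i$ lifts modulo the ideal generated by these derivatives and $\mathfrak n\mathfrak j_0$. By (F2), the curvature class vanishes modulo that ideal. Hence the $\partial_vh_i(w_i)$ generate $\mathfrak j_0$.

By (F1), integration over $Z$ factors through $d:\mathcal X^3\to\mathcal X^4$. The differential of the Chern–Simons form is $\frac12\operatorname{tr}\Theta^2$. Therefore $\mathrm{CS}(\theta|_Z)\in\mathfrak j_0^2$.

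**Cutting $Z$.** Orient the components of $L$ so that the meridians match, and orient $Z$ so that the marked bases are positive for $E$. Let $\epsilon_i$ compare this orientation with that of $Y_i$. The marked basis is $(a,-\epsilon_ib)$ for type $A$, and $(b,\epsilon_ia)$ for type $B$.

For type $A$, put $x_i=\lambda(w_i)$. For type $B$, adjoin a new matrix variable $z_i$ and put $x_i=u(w_i)+z_i$. Let $S=S_0[[z]]$ and $\mathfrak j=\mathfrak j_0+(z)$. Computing $\mathrm{CS}$ piece by piece, using §3.1, gives
$$f(x)+\sum_A\epsilon_ih_i(w_i)+\sum_B\epsilon_i\bigl(h_i(w_i)-\langle x_i,\lambda_i\rangle\bigr)\in\mathfrak j^2.\tag{3.3}$$

**Replacing $\lambda$ by $\Lambda$.** For type $A$, put $x_i'=e^{x_i}-1$. For type $B$, put $\lambda_i^E=\epsilon_i\ell_i(x)$ and $\Lambda_i^E=e^{\lambda_i^E}-1$, and define $x_i'$ by
$$\langle x_i',\,\cdot\,\rangle=\langle x_i,\,D\log_{1+\Lambda_i^E}(\cdot)\rangle.$$
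Set
$$f'(x')=f(x)+\sum_B\epsilon_i\bigl(\langle x_i',\Lambda_i^E\rangle-\langle x_i,\lambda_i^E\rangle\bigr).$$
Here $x_i'-x_i\in\mathfrak m\mathfrak m_i$. The added terms lie in $\mathfrak m_i$ and are at least quadratic in $\ell_i$. So $f'\in f_L+\mathfrak r$, by Lemma 3.3 if $n\ge3$ and by degree if $n=2$.

Since $\lambda_i\equiv\lambda_i^E\pmod{\mathfrak j}$, Taylor's formula turns (3.3) into
$$f'(x')+\sum\varepsilon_ih_{M_i}(x_i';\,\cdot\,)\in\mathfrak j^2,$$
where $\varepsilon_i=\epsilon_i$ for type $A$ and $\varepsilon_i=-\epsilon_i$ for type $B$.

**Removing the error.** The derivatives in $v$ generate $\mathfrak j_0$. For type $B$, the derivative in $\Lambda_i$ is $\pm z_i$ modulo $\mathfrak j_0+\mathfrak n\mathfrak j$. So the fibre derivatives generate $\mathfrak j$. The fibre Hessian lies in $\mathfrak n$ because $h\in\mathfrak n^3$.

Lemma 3.1 gives an exact solution, after a correction in $\mathfrak j\subset\mathfrak n^2+(x')$. By (F3), $x'$ together with linear coordinates $t$ on $K\otimes\mathfrak g$ is a coordinate system for $S$, and the tangent is as claimed. For general $g$, use the conjugate representation $g_i^{-1}\rho g_i$ on $Y_i$. ∎

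## 4. An algebraic model with multilinear link terms

### 4.1. Stabilisation

Let $s$ denote a quadratic form on $\mathfrak g$ whose coefficients are new variables. Define operations on potentials by
$$(\mathsf FG)(x;x',w)=\langle x,x'\rangle-G(x';w),\qquad(\mathsf KG)(x;s,w)=G(x;w)+s(x).$$
The composite $\mathsf P=\mathsf{FKF}$ is
$$\mathsf PG=G(x';w)+\langle y,x-x'\rangle-s(y).$$
Since $h_B=\mathsf Fh_A$, the potentials
$$G_A=\mathsf{PKP}h_A,\qquad G_B=\mathsf{KPK}h_B$$
satisfy $G_A=\mathsf FG_B$.

Call the fibre variables other than $v$ *auxiliary*. An auxiliary variable is *free for $M$* if it is an $x'$ or an $s$ introduced by a factor $\mathsf P$ in the formula for $G_M$. Otherwise it is *bound*. Every auxiliary variable of $G_B$ is free for exactly one side. The one additional matrix variable of $G_A$ is bound.

**Proposition 4.1.** *For every filling and every $g$, the potentials $G_{M_i}$ have a solution with $f=f_L^g$ exactly. One can write $t=(t_0,t_1)$ so that its tangent has these properties:*

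- *the $v$-components identify $t_0$-space with $K^g$ and do not involve $t_1$;*
- *the free auxiliary components are the coordinates $t_1$;*
- *if $n\ne2$, the bound auxiliary components vanish.*

*Proof.* During the proof we allow $f$ to depend on $t$. The free variables $s$ are included in $t$ from the start.

**Applying $\mathsf K$.** Suppose $f-f'=\sum\varepsilon_iq_i(x_i)$, for quadratic forms $q_i$ with coefficients in $\mathfrak n$. Setting $s_i=q_i$ turns a solution for $(G_i,f)$ into one for $(\mathsf KG_i,f')$. If $f-f'\in\mathfrak r$, the coefficients can be taken in $\mathfrak m$, so their tangent is zero.

**Applying $\mathsf P$ at a chosen set of indices.** Write $G=\sum\varepsilon_iG_i$, and absorb the signs into $y$ and $s$. Define $x^0,y^0$ as series in $(x,t)$, and define $\tau_sf$, by
$$y^0=-\partial_xf(x^0),\qquad x=x^0+\partial s(y^0),\qquad(\tau_sf)(x)=f(x^0)-s(y^0).$$
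Only the chosen indices are changed. Differentiation gives $\partial_x(\tau_sf)=-y^0$, so $\tau_{-s}$ is inverse to $\tau_s$. For $n\ge3$, both preserve $f_L^g+\mathfrak r$, by Lemma 3.3.

Let $\phi$ be a solution for $f$. Put $w=\phi(x^0,t)$ and $x'=x^0+t'$, with new variables $t'$. Choose $y$ so that
$$G(x';w)=G(x^0;w)+\langle y,t'\rangle,\qquad y\equiv\partial_xG(x^0;w)\pmod{t'}.$$
Then
$$\tau_sf+G(x';w)+\langle y,x-x'\rangle-s(y)=-s(y-y^0).\tag{4.1}$$

Let $\mathfrak j=(t',\partial_wG(x^0;w))$. Differentiating (3.2) shows that $y-y^0\in\mathfrak j$. The derivatives of the left side of (4.1) in $w$ and $y$ are $\partial_wG(x';w)$ and $-t'-\partial s(y-y^0)$. They generate $\mathfrak j$ by Nakayama's lemma.

The error in (4.1) lies in $\mathfrak n\mathfrak j^2$. Lemma 3.1 removes it without changing linear terms. The linear part of $y$ can be taken to be that of $\partial_xG$, which is zero or, up to sign, that of the preceding bound matrix variable. So $y$ has zero tangent. We have obtained a solution for $\tau_sf$.

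**The case $n\ge3$.** Start from Proposition 3.5. Apply $\mathsf P$ at the type $A$ indices. Apply $\mathsf K$ at all indices to change the link term to $\tau_{-s}f_L^g$. Apply $\mathsf P$ at all indices to reach $f_L^g$. Finally apply $\mathsf K$, with $q_i=0$, at the type $B$ indices. The case $n=1$ is the same, with all link terms zero.

**The case $n=2$.** Both sides have type $B$. Write $f_L^g=\langle Cx_1,x_2\rangle$. Applying $\mathsf P$ at index 2 sends $f_L^g-s_2(Cx_1)$ to $f_L^g$. Use the inner $\mathsf K$ to reach the former series, and then apply $\mathsf P$ at index 2. Applying $\mathsf P$ at index 1 adds $s_1(C^tx_2)$, which the outer $\mathsf K$ removes. ∎

### 4.2. Algebraisation

**Proposition 4.2.** *There is an algebraic series $H\in\mathcal O$ such that $\mathsf{KF}h$ and $\mathsf{KF}H$ differ by a formal change of variables that fixes the parameter and is tangent to the identity.*

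*Proof.* Fill $Y$ by a solid torus killing $b$. Extend its connection by $\lambda\,da+u\beta$, where $\beta$ is any 1-form extending $db$. The result $\theta$ is flat modulo $I$, its holonomy lies in $\Gamma(\mathcal O/I)$, and $\mathrm{CS}(\theta)\equiv h\pmod{I^2}$.

**Step 1: making the derivatives algebraic modulo each $I^r$.** Call a formal form *tame* if, for every $r$, it is congruent modulo $I^r$ to an element of $\mathcal A\otimes\mathcal O$. Tameness is preserved by products, by parameter derivatives, and by linear maps of the form coefficients. It can be checked simplex by simplex. A tame gauge transformation that is constant modulo $I$ has a tame inverse.

For each simplex $\sigma$, fix a linear extension operator from $\partial\sigma$ to $\sigma$ that preserves constants. Transport from the base point gives a frame $\gamma_\sigma$ on $\sigma$ that is parallel modulo $I$. The transition functions are congruent to constants in $\Gamma(\mathcal O/I)$.

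We alter $\theta$ and these frames by terms in $I$ so that all transitions and all local connection forms $\theta^{\gamma_\sigma}$ are tame. Suppose this has been done on $\partial\sigma$.

1. Redefine $\gamma_\sigma$ on the proper faces $\tau$, in order of dimension, by extending the tame function $\gamma_\tau^{-1}\gamma_\sigma$ from $\partial\tau$ to $\tau$. At a vertex, use an algebraic lift of the constant.
2. Extend the resulting change in $\gamma_\sigma$ over $\sigma$.
3. Extend the tame form $\theta^{\gamma_\sigma}|_{\partial\sigma}$, which vanishes modulo $I$, over $\sigma$.

Let $c$ be $\mathrm{CS}$ of the new connection. Then $c\equiv h\pmod{I^2}$.

For a parameter derivative $\partial$, the same induction gives a global $\mathfrak g$-valued function $\xi$ such that each $\gamma_\sigma^{-1}\xi\gamma_\sigma-\gamma_\sigma^{-1}\partial\gamma_\sigma$ is tame. Then $\partial\theta+d_\theta\xi$ is tame in every frame. By the Bianchi identity,
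$$\partial c=\int\operatorname{tr}\bigl((\partial\theta+d_\theta\xi)\,\Theta\bigr).$$
So $\partial c$ is tame and lies in $I$.

**Step 2: $c$ is algebraic modulo $I^2$.** Faithful flatness has the following consequence. If $\mathcal M\to\mathcal M'$ is an injection of finite $\mathcal O$-modules, then an element of $\hat{\mathcal M}$ whose image lies in $\mathcal M'$ belongs to $\mathcal M$.

Let $\mathfrak p\supset I$ be a prime of $\mathcal O$. In characteristic zero, a series without constant term lies in the radical of its gradient ideal. Since $\mathcal O$ is excellent, $\mathfrak p\hat{\mathcal O}$ is radical. So $c\in\mathfrak p\hat{\mathcal O}$.

Suppose $c-c_r\in\mathfrak p^{(r)}\hat{\mathcal O}$ with $c_r\in\mathcal O$, where $\mathfrak p^{(r)}$ is the symbolic power. The gradient defines an $\mathcal O$-linear map
$$\mathfrak p^{(r)}/\mathfrak p^{(r+1)}\longrightarrow(\mathcal O/\mathfrak p^{(r)})^{\dim\mathcal O}.$$
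It is injective by the Zariski–Nagata description of symbolic powers by vanishing of derivatives. By Step 1, the image of $c-c_r$ is algebraic. Hence $c$ is algebraic modulo $\mathfrak p^{(r+1)}$, and by induction modulo every symbolic power.

By primary decomposition, $I^2$ contains a finite intersection of such symbolic powers. Faithful flatness now shows that $c$, and so $h$, is algebraic modulo $I^2$.

**Step 3: the change of variables.** Approximating coefficients by polynomials, we find $H\in\mathcal O$ with $H-h\in\mathfrak n^2I^2$. Write $w=(\Lambda,v)$. Lemma 3.1 gives $\eta_0\in\mathfrak n^2I$ with $h(w+\eta_0)=H(w)$.

The derivatives $(\partial_kh)(w+\eta_0)$ still generate $I$. So, writing $\eta_0^\Lambda$ for the $\Lambda$-component,
$$\langle x,\eta_0^\Lambda\rangle=\sum\eta_{1,k}\,(\partial_kh)(w+\eta_0),$$
where $\eta_1$ is linear in $x$ with coefficients in $\mathfrak n^2$. The substitution $w\mapsto w+\eta_0+\eta_1$ takes $\mathsf Fh$ to $\mathsf FH$ modulo $\mathfrak n^2(x)^2$. A shift of $s$ by terms in $\mathfrak n^2$ removes the remainder. ∎

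We replace $h$ by $H$ in $G_A$ and $G_B$. Proposition 4.1 still holds, and its equation (3.2) is now algebraic.

Artin's approximation theorem [Ar] says that a formal solution of such an equation agrees, to any prescribed order, with a solution in algebraic power series. We choose algebraic solutions with the same tangents. By Eisenstein's theorem, finitely many algebraic series over $\mathbb Q$ have all their coefficients in one ring $\mathbb Z[1/D]$.

## 5. Dual lattices in characteristic $p$

Fix finitely many fillings. Choose a finite set $\Sigma\subset GL_N(\mathbb Q)$ whose adjoint operators span $\operatorname{End}(\mathfrak{sl}_N)\oplus\operatorname{End}(\mathbb Q\cdot1)$. Such a set exists by Burnside's theorem.

Reduce the potentials, and the solutions for all $g\in\Sigma^n$, modulo a large prime $p>N$. We choose $p$ so that the spanning property and the nonvanishing in Lemma 3.4 persist. From now on
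$$k=\mathbb F_p,\qquad R=k[[\hbar]],\qquad\mathbb K=k((\hbar)).$$
*Integral* means defined over $R$.

### 5.1. Truncated calculus

For variables $w$, let $k\{w\}=k[w]/(w_j^p)$, and let $\Omega(w)$ be its de Rham complex. Put $\kappa(q)=q^{p-1}dq$. Let $\int$ extract the coefficient of $\prod\kappa(w_j)$. It kills exact forms and defines a perfect pairing on $\Omega(w)$. The cohomology is the exterior algebra on the classes $[\kappa(w_j)]$. These facts reduce to the case of one variable.

The map $q\mapsto[\kappa(q)]$ is linear on $\mathfrak n$, because its failure of additivity is the differential of the integer polynomial $((q+q')^p-q^p-q'^p)/p$. It kills products, because $q^p=0$. Consequently:

> **(5.1)** Pullback of forms along a family $w=\phi(x,t)$, with $x$ held constant, acts on cohomology through $\partial_t\phi(0)$. In particular, the action is independent of $x$.

For $G\in\mathfrak n^2$, there is a unique $e(G)\in\mathbb K\{w\}$ with constant term 1 and
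$$\hbar\,de(G)=e(G)\,dG.$$
To construct it, multiply the truncated exponentials $\sum_{j<p}(q/\hbar)^j/j!$ over the monomial terms $q$ of $G$. This works because $\kappa(q)=0$ for each such term. It is unique because closed functions are constant. Uniqueness shows that $e(G+G')=e(G)e(G')$, and that $e$ commutes with substitutions.

### 5.2. The lattices

For a side $M$, put $d(M)=\dim\mathbf V_{M^c}$. Let $o_M$ generate $\bigwedge^{d(M)}\mathbf V_{M^c}$, and put
$$\mathcal H(M)=\mathbb K\{x\}\otimes\textstyle\bigwedge^{d(M)}\mathbf V.$$
Pair $\mathcal H(A)$ with $\mathcal H(B)$ using the wedge product and the perfect pairing
$$(P,Q)=P(\hbar\partial_x)Q\big|_{x=0}.$$
Here the trace form identifies $\mathfrak g$ with its dual.

For a filling, let $[K^g]\in\bigotimes\bigwedge^{d(M_i)}\mathbf V_i$ be the component of this multidegree in the Plücker vector of $K^g$. Since $K^g$ is a graph, we can normalise it so that $\bigotimes o_{M_i}$ has coefficient 1.

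For an $R$-lattice $\mathcal L$, put $\mathcal L^+=\mathcal L$, and let $\mathcal L^-$ be its image under $\hbar\mapsto-\hbar$.

**Proposition 5.1.** *Each wall has mutually dual lattices $\mathcal L(A)\subset\mathcal H(A)$ and $\mathcal L(B)\subset\mathcal H(B)$ such that, for each of our fillings and each $g\in\Sigma^n$,*
$$e(-f_L^g)\otimes[K^g]\ \in\ \bigotimes_i\mathcal L^{\varepsilon_i}(M_i).\tag{5.2}$$

*Proof.* Let $\kappa_M$ be the product of the forms $\kappa$ of the auxiliary variables free for $M$. A *witness* for $M$ is a closed form
$$\Xi\in\mathbb K\{x\}^*\otimes\Omega(w)$$
of degree $d(M)+\deg\kappa_M$ such that $e(G_M)\Xi$ is integral. Here $w$ denotes the fibre variables of $G_M$. The *symbol* of $\Xi$ is the coefficient of $\kappa_M$ in its class, regarded as an element of $\mathcal H(M)^*$. Conjugating $\hbar$ gives witnesses for $-G_M$.

**Witnesses pair integrally with a filling.** Take witnesses $\Xi_i$ for $\varepsilon_iG_{M_i}$. If $n=2$, assume their classes involve no bound auxiliary variable. By (3.2),
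$$e(-f_L^g)\prod\phi_i^*\Xi_i=\prod\phi_i^*\bigl(e(\varepsilon_iG_{M_i})\Xi_i\bigr),$$
and the right side is integral. Integrate over $t$ and evaluate on $1\in\mathbb K\{x_1,\dots,x_n\}$. By (5.1) and Proposition 4.1, the result is, up to a unit, the value of the product of the symbols on $e(-f_L^g)\otimes[K^g]$.

It therefore suffices to define the lattices so that every element of $\mathcal L(M)^*$ is the symbol of such a witness.

**Definition of the lattices.** Let $w$ be the fibre variables of $G_B$, and put
$$\mathcal C=e(G_B)\bigl(R\{x\}\otimes\Omega(w)\bigr).$$
Take the closed forms in $\mathcal C$ of degree $d(A)+\deg\kappa_A$, and extract the coefficient of $\kappa_A$ from their classes. This gives a lattice in
$$\mathbb K\{x\}\otimes\textstyle\bigwedge^{d(A)}\mathbf V^*\cong\mathcal H(B).$$
Call it $\mathcal L(B)$, and let $\mathcal L(A)$ be its dual.

**Witnesses for $B$.** An element of $\mathcal L(B)^*$ defines an integral functional on the closed forms in $\mathcal C$ that kills exact forms. The closed forms are a direct summand of $\mathcal C$, so the functional extends integrally to $\mathcal C$. Represent the extension as pairing with a form $\Xi$.

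Then $\Xi$ is closed and $e(G_B)\Xi$ is integral. Its class is, up to sign, the given element times $\kappa_B$, because the free variables of $A$ and $B$ partition the auxiliary variables.

**Witnesses for $A$.** Rename the parameter of $G_B$ as $x'$, so that $G_A=\langle x,x'\rangle-G_B$. Given a closed form $\omega=e(G_B)\nu\in\mathcal C$, define
$$\Xi(P)=P(\hbar\partial_{x'})\omega\big|_{x'=0}.$$
This form is independent of $x'$ and closed. Taylor's formula in $\mathbb K\{x'\}$ gives
$$(e(G_A)\Xi)(P)=e(G_B)^{-1}P(\hbar\partial_{x'})\omega=P(\hbar\partial_{x'}+\partial_{x'}G_B)\,\nu,$$
which is integral whenever $P$ is. So $\Xi$ is a witness. Its symbol is the element of $\mathcal L(B)=\mathcal L(A)^*$ defined by $\omega$. ∎

A one-component filling with $\mathsf T=0$ gives
$$1\otimes o_M\in\mathcal L^\pm(M).\tag{5.3}$$

### 5.3. Leading terms

Give $\hbar$ weight 5. Give $x$ weight 2 on type $A$ sides and weight 3 on type $B$ sides. We also allow weights on bases of $V_A$ and $V_B$. The pairing of $\mathcal H(A)$ with $\mathcal H(B)$ is then homogeneous. The *leading term* of an element is its part of lowest weight.

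For an essential link, $f_L^g/\hbar$ has positive weight, since either $n\ge3$ or both sides have type $B$. So $e(-f_L^g)-1$ has leading term $-f_L^g/\hbar$.

Let $\mathcal U$ be a graded space with a chosen nonzero homogeneous vector $o$. Call a lattice in $\mathbb K\{x\}\otimes\mathcal U$ *weak* if, for every nonzero traceless $c$, it contains an element with leading term $\hbar^{-1}\langle c,x\rangle\otimes o$. Conjugating $\hbar$ preserves weakness.

**Lemma 5.2.** *Let $L$ be essential. Suppose that for every $g\in\Sigma^n$, the lattice $\bigotimes\mathcal L_i$ contains an element with leading term $\hbar^{-1}f_L^g\otimes\bigotimes o_i$. Then some $\mathcal L_i$ is weak.*

*Proof.* The leading terms of a lattice span a graded free $k[\hbar]$-module $\operatorname{gr}\mathcal L$. Lifts of a homogeneous basis form an $R$-basis, so $\operatorname{gr}$ commutes with tensor products.

Suppose no $\mathcal L_i$ is weak. Then there are non-scalar matrices $e_i$ orthogonal to the subspaces
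$$\{c:\ \hbar^{-1}\langle c,x\rangle\otimes o_i\in\operatorname{gr}\mathcal L_i\}.$$
Evaluation at $e_i$ maps $\operatorname{gr}\mathcal L_i\cap(\mathfrak g^*[\hbar^{\pm1}]\otimes o_i)$ into $k[\hbar]$. This submodule is a direct summand, so evaluation extends to $\operatorname{gr}\mathcal L_i$.

Applying the product of these functionals gives $f_L^g(e_1,\dots,e_n)=0$ for all $g\in\Sigma^n$. But the $\Sigma$-conjugates of each $e_i$ span a space containing $\mathfrak{sl}_N$. This contradicts Lemma 3.4. ∎

## 6. Proofs of the theorems

### Proof of Theorem A

Suppose an essential link $L$ bounds an acyclic standard family of copies of $M$, and an essential link $L'$ bounds untwisted copies of $M^c$. Pass to minimal essential sublinks. The core of a type $A$ side bounds rationally in that side. So a two-component essential link, which has nonzero linking number, can occur only for type $B$. Apply §5 to the two fillings from Lemma 2.1 and to the one-component filling of $M$.

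For $L$, the map $\mathsf T$ is strictly block triangular after reordering. Only the diagonal term of the Plücker vector then has the required multidegree, so $[K^g]=o_M^{\otimes n}$.

Put $\mathcal L_o=\{P:P\otimes o_M\in\mathcal L(M)\}$. Since $\mathcal L_o\otimes o_M$ is a direct summand of $\mathcal L(M)$, equations (5.2) and (5.3) give
$$e(-f_L^g)-1\in\bigotimes\mathcal L_o^{\varepsilon_i}.$$
By Lemma 5.2, $\mathcal L_o$ is weak.

Now take the filling of $L'$, with signs $\varepsilon_i'$ and subspace $K'$, and fix $g$. Choose traceless $c_i$ with $f_{L'}^g(c)\ne0$. Choose $P_i\in\mathcal L_o^{\varepsilon_i'}$ with leading term $\hbar^{-1}\langle c_i,x\rangle$.

Pair $\bigotimes(P_i\otimes o_M)$ with (5.2) for $L'$, using the conjugate pairing at indices with $\varepsilon_i'=-1$. The exterior factor is a nonzero constant, because $K'$ is a graph. No condition on its map $\mathsf T$ is needed here. By duality,
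$$\bigl(e(-f_{L'}^g),\ \textstyle\bigotimes P_i\bigr)\in R.$$

The term 1 contributes $\prod P_i(0)$. This lies in $R$, since each $P_i(0)$ has weight greater than $-5$. The remaining terms contribute a series with leading term $\pm\hbar^{-1}f_{L'}^g(c)$, which is not integral. This is a contradiction. ∎

The Corollary follows because standard embeddings are untwisted.

### A criterion for Theorems B and C

**Proposition 6.1.** *There do not exist $n\ge3$ walls, with finite increasing filtrations of all the spaces $V_M$, such that:*

1. *every side has a one-component filling with $\mathsf T=0$;*
2. *for every choice of one side from each wall, there is a filling whose map $\mathsf T$ strictly lowers the filtration.*

*Proof.* Apply §5 to these finitely many fillings. Choose bases adapted to the filtrations, and give a vector of level $d$ weight $-3nd$.

The lattices $\mathcal L(A)$ and $\mathcal L(B)$ of a wall cannot both be weak. Otherwise two of their elements would pair with leading term a nonzero multiple of $\hbar^{-1}\langle c,c'\rangle$, for any traceless $c,c'$ with $\langle c,c'\rangle\neq0$. Choose from each wall a side whose lattice is not weak, and take the corresponding filling.

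Every term of $[K^g]-\bigotimes o_{M_i}$ has weight at least $3n$ more than $\bigotimes o_{M_i}$. The weight of $f_L^g/\hbar$ is less than $3n$. Therefore
$$e(-f_L^g)\otimes[K^g]-1\otimes\textstyle\bigotimes o_{M_i}$$
has leading term $-\hbar^{-1}f_L^g\otimes\bigotimes o_{M_i}$. It lies in $\bigotimes\mathcal L^{\varepsilon_i}(M_i)$ by (5.2) and (5.3). Lemma 5.2 gives a contradiction. ∎

### Proof of Theorem B

The cores of the type $A$ sides bound disjoint rational 2-chains, so the linking numbers vanish. Pass to a minimal essential sublink, which has $n\ge3$ components. Let level $d$ of $V_M$ consist of the classes killed by all composites of $d$ linking maps. Lemma 2.1 then supplies the data excluded by Proposition 6.1. ∎

### Proof of Theorem C

**The boundary.** The zero surgery $Z_0$ is the union of the exterior $E$ of $L$ and pieces $Q_i$. Each $Q_i$ is the boundary of a once self-plumbed 2-handle with its attaching region removed. This is the usual Whitehead-link diagram of a kinky handle [GS, §6.1].

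Thus $Q_i$ contains a nonseparating torus $T_i$, and cutting along it gives $P\times S^1$, where $P$ is a pair of pants. The fibre is $\ell_i$. The identification of the two copies of $T_i$ exchanges the fibre and the boundary curve of $P$. The third boundary curve of $P$ is $\pm(m_i+k_i\ell_i)$ for some integer $k_i$.

The tori define an epimorphism from $\pi_1Z_0$ to a free group. It takes the meridians of $\mathrm{Wh}(L)$ to conjugates of the free generators, up to inversion.

Suppose $Z_0=\partial W$, where $W$ is homotopy equivalent to a wedge of circles. By Poincaré duality, the boundary of the universal cover $\widetilde W$ is connected and has trivial integral first homology. Hence $W$ is orientable, and $\pi_1Z_0\to\pi_1W$ is onto with perfect kernel. The epimorphism above therefore factors through $\pi_1W$. The two free groups have the same rank, so the induced map is an isomorphism.

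Attaching 0-framed 2-handles along meridians deletes link components and preserves the hypothesis on $W$. So we may assume that $L$ is minimal, with $n\ge3$.

**Cutting $W$.** Topological transversality [FQ, §9.5] gives disjoint two-sided 3-manifolds $Y_i\subset W$ with $\partial Y_i=T_i$. Discard their closed components. This does not change the associated homomorphism on $\pi_1W$, because $\pi_1Z_0$ surjects onto it.

The cut-open manifold $X$ is connected, and $\widetilde W$ is a tree of copies of $X$. A lift of $Y_i$ divides $\widetilde W$ into two *half-trees* $M$ and $M^c$. Put $\partial^+M=M\cap\partial\widetilde W$. Up to deck translation there are $2n$ half-trees, and each is adjacent once to a fixed copy of $X$.

Define the meridian of $M$ to be the fibre of the adjacent copy of $P\times S^1$ inside $\partial^+M$. It is null-homologous in $\partial^+M$, because the linking numbers of $L$ vanish.

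**Forms on half-trees.** A compact manifold has finite homotopy type [W]. So we can replace $X$, relative to its boundary, by a finite complex, and assemble these models over the tree. Let $\mathcal A_\infty$ consist of the forms that are locally constant functions outside a finite subcomplex. Its cohomology satisfies
$$H^q_\infty=H^q_c\quad(q\ge2),\qquad H^1_\infty=\operatorname{im}(H^1_c\to H^1).$$

Since $W$ is homotopy equivalent to a finite graph, $H^q_\infty(\widetilde W)=0$ for $q\ge1$. Hence the Mayer–Vietoris isomorphisms (2.1) hold for half-trees, with $H_\infty$ in place of $H$.

Similarly, $H^1_\infty$ and $H^2_\infty$ of $\partial\widetilde W$ vanish. By Mayer–Vietoris, $H^1_\infty(\partial^+M)$ maps isomorphically onto the annihilator of the meridian in $H^1(T)$. For $q=2,3$, duality gives $H^q_\infty(\partial^+M)=H_{3-q}(\partial^+M,T)=0$.

So there is a closed 1-form $\omega_M$, linear on $T$, for which
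$$\mathbb Q\oplus\mathbb Q\,\omega_M\hookrightarrow\mathcal A_\infty(\partial^+M)$$
is a quasi-isomorphism. As in Lemma 2.1, each $Y_i$ is a wall, with $V_M=\ker(H^1_\infty M\to H^1T)$.

**The fillings.** For each $i$, choose one of the two corresponding half-trees $M_i$ adjacent to $X$. Let $X'$ be the union of $X$ and the $n$ unchosen half-trees.

Let $\mathcal X\subset\mathcal A_\infty(X')$ consist of the forms whose restriction to each unchosen $\partial^+M$ lies in $\mathbb Q\oplus\mathbb Q\omega_M$. Restriction to these pieces is onto, so $\mathcal X$ has the same cohomology as $\mathcal A_\infty(X')$.

In $\partial X'$, replace each unchosen $\partial^+M$ by a solid torus with the same meridian. This fills one hole in each pair of pants. The result is $Z=E\cup\bigcup Y_i$, with markings $(m_i+k_i\ell_i,\ell_i)$. Extending each $\omega_M|_T$ as a closed form over its solid torus defines $\mathcal X\to\mathcal A(Z)$.

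A closed 3-form in $\mathcal X$ has compact support and vanishes on the replaced pieces. Stokes' theorem on $X'$ gives (F1). The proof of Lemma 2.1 gives (F2) and (F3). It also shows that the diagonal blocks of $\mathsf T$ vanish and that the others are the restrictions $V_{M_j^c}\to V_{M_i}$.

The same construction with $X'=M^c$, replacing all of $\partial^+M^c$ by a solid torus, gives a one-component filling of $M$ with $\mathsf T=0$.

**The filtrations.** Let level $d$ of $V_M$ consist of the classes that vanish on all half-trees at depth $d$ inside $M$. Depth zero means $M$ itself. Classes in $V_M$ have compactly supported representatives, and $V_M$ is finite-dimensional, so this filtration is finite.

For $i\ne j$, the half-tree $M_i$ has depth one in $M_j^c$. Thus $\mathsf T$ strictly lowers the filtration. This contradicts Proposition 6.1. ∎
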